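\documentclass[11pt,reqno]{amsart}
\usepackage[margin=24mm]{geometry}
\usepackage{amssymb,amsmath,amsthm}
\allowdisplaybreaks
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbf E}
\newcommand{\Pp}{\mathbf P}
\newcommand{\HH}{\mathcal H}
\newcommand{\II}{\mathcal I}
\newcommand{\JJ}{\mathcal J}
\newcommand{\FF}{\mathcal F}
\newcommand{\I}{\mathbf 1}
\newcommand{\w}{\omega}
\newcommand{\e}{\varepsilon}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Var}{Var}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{assumption}[theorem]{Assumption}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\begin{document}
\title[Eddy diffusivity of steady Gaussian flows]{Eddy diffusivity of steady Gaussian flows in the limit of vanishing noise}
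\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study a particle in a time-independent divergence-free random drift on $\R^d$, $d\ge4$, as the molecular diffusivity tends to zero. Suppose that the drift has a Gaussian component with a power-law spectrum of H\"older exponent $\beta<1/2$; Kolmogorov's exponent is $1/3$. We prove that the effective diffusivity then stays between two positive constants. No small parameter, mean flow or decorrelation in time is assumed. For a class of smooth Gaussian drifts we also prove the lower bound for every symmetric L\'evy noise of finite variance, including the zero noise. Both results come from an estimate of the information that one trajectory carries about the drift.

\medskip
\noindent\textbf{Keywords:} stochastic homogenization; divergence-free drift; effective diffusivity; residual diffusivity; Cameron--Martin space.

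\medskip
\noindent\textbf{MSC 2020:} 60K37; 35B27; 60G15; 76F25.
\end{abstract}
\maketitle

\section{Introduction and main results}

\subsection{Background}
Consider the random operator
\[
L^\w f(x)=L_0f(x)+\langle b(x;\w),\nabla f(x)\rangle ,
\]
where $L_0$ is a symmetric L\'evy operator with finite second moments and $b$ is a stationary divergence-free field of mean zero. If $b$ has a stationary stream matrix with enough moments, then $L^\w$ homogenizes to the generator of a Brownian motion with some covariance matrix $\bar A$. For $L_0=\kappa\Delta$ we refer to \cite{PV,Oe,FK,KLO}, and for random walks to \cite{KT,To}. Chen, Wang and Yin \cite{CWY} recently proved such a theorem for a class of non-local operators $L_0$, and expressed $\bar A$ through a corrector.

These theorems say little about the size of $\bar A$, which is the main physical question. The theory of turbulent transport going back to Taylor \cite{Ta} assumes that a random flow produces an \emph{eddy diffusivity} whose order does not depend on the molecular diffusivity $\kappa$. Kraichnan \cite{Kr} tested this numerically for Gaussian fields, including steady ones. The general rigorous bounds for $L_0=\kappa\Delta$ are far from it:
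\begin{equation}\label{e:AM}
2\kappa\,{\rm Id}\le \bar A_\kappa\le (2\kappa+C\kappa^{-1})\,{\rm Id};
\end{equation}
see Avellaneda and Majda \cite{AM} and the survey \cite{MK}. Shear flows attain both orders in \eqref{e:AM}, and planar cellular flows have $\bar A_\kappa\asymp\kappa^{1/2}$ \cite{FP,Ko}. For smooth planar random flows the predicted order is $\kappa^{3/13}$ \cite{Is}.

Diffusion without molecular noise has been proved when the field is renewed in time \cite{CX,FK2}, and when it is a weak perturbation of a constant flow \cite{KP}. In both cases the particle keeps meeting fresh randomness. Residual diffusivity is also known for certain expanding maps \cite{CIN}. Estimates uniform in $\kappa$ have been obtained for fields that are white in time (see \cite{DGP} and its references), for a deterministic time-dependent fractal flow \cite{AV}, and by Armstrong, Bou-Rabee and Kuusi \cite{ABK} for steady multiscale fields of regularity close to $-1$, where each scale is a small perturbation. In the opposite direction, anomalous dissipation is ruled out for some classes of steady random fields in \cite{BBDM}.

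A steady continuous field of mean zero has none of these features. The particle may revisit a region many times and finds the same velocity there each time. To our knowledge, neither half of $\bar A_\kappa\asymp1$ was known for such a Gaussian field with a non-degenerate spectrum in any dimension $d\ge3$. We prove both halves for $d\ge4$.

\subsection{Framework and main results}
Throughout, $d\ge4$. The drift is $b=b^0+g$, where $b^0$ and $g$ are independent stationary divergence-free fields, and $g$ is centered Gaussian with spectral density matrix $\mathsf R$:
\[
\E[g(x)\otimes g(0)]=\int_{\R^d}e^{i\langle \xi,x\rangle}\mathsf R(\xi)\,d\xi .
\]
Let $\Pi(\xi)$ be the orthogonal projection onto $\xi^\perp$. We study the solution of
\begin{equation}\label{e:sde}
X_t=\int_0^tb(X_s)\,ds+\sqrt{2\kappa}\,W_t+Z_t .
\end{equation}
Here $W$ is a standard Brownian motion, $Z$ is a symmetric L\'evy process with $\E|Z_1|^2\le1$, and $b,W,Z$ are independent. The symbols $\Pp$ and $\E$ refer to the average over all of them. For a matrix field $k$ we write $(\dv k)_i=\sum_j\partial_jk_{ij}$.

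\begin{assumption}\label{a:rough}
There are $\beta\in(0,1/2)$ and $c_0,C_0>0$ with the following properties.
\begin{itemize}
\item[(i)] $\mathsf R(\xi)\ge c_0|\xi|^2(1+|\xi|)^{-d-2-2\beta}\,\Pi(\xi)$ for a.e.\ $\xi$.
\item[(ii)] $\int|\xi|^{-2}\,{\rm tr}\,\mathsf R(\xi)\,d\xi<\infty$, and $\E|g(x)-g(0)|^2\le C_0|x|^{2\beta}$ for all $x$.
\item[(iii)] $b^0=\dv k^0$, where $k^0$ is a stationary antisymmetric matrix field, independent of $(g,W,Z)$, and $\|k^0\|_{C^{1,\alpha}(B(0,1))}$ has moments of all orders for every $\alpha<\beta$.
\end{itemize}
\end{assumption}

\begin{theorem}\label{t:main}
Suppose that Assumption \ref{a:rough} holds and $Z=0$. There is $C<\infty$ such that for all $\kappa\in(0,1]$, $t\ge1$ and unit vectors $e$,
\begin{equation}\label{e:main}
C^{-1}t\le \E\langle X_t,e\rangle^2\le Ct,\qquad \int_0^\infty\Pp(|X_s|\le1)\,ds\le C .
\end{equation}
In particular, the covariance matrix $\bar A_\kappa$ of any limit law of $t^{-1/2}X_t$ as $t\to\infty$ satisfies
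\[
C^{-1}\,{\rm Id}\le\bar A_\kappa\le C\,{\rm Id},\qquad 0<\kappa\le1 .
\]
\end{theorem}

For the lower bound, roughness can be replaced by correlations that decay like $|x|^{1-d}$. The noise may then be non-local, degenerate or absent.

\begin{assumption}\label{a:smooth}
We have $b^0=0$, the realizations of $g$ are $C^1$, and
$\mathsf R(\xi)\ge c_0|\xi|^{-1}|\hat\eta(\xi)|^2\,\Pi(\xi)$
for some $c_0>0$ and some even probability density $\eta\in C_c^\infty(B(0,1))$.
\end{assumption}

\begin{theorem}\label{t:smooth}
Suppose that Assumption \ref{a:smooth} holds. There is $c>0$, depending only on the law of $g$, such that $\E\langle X_t,e\rangle^2\ge ct$ for all $\kappa\in[0,1]$, all $Z$ as in \eqref{e:sde}, all $t\ge1$ and all unit vectors $e$.
\end{theorem}

\begin{remark}
\begin{itemize}
\item[(i)] Both bounds in \eqref{e:AM} can be proved by adding a small drift $F$ and absorbing it into the Brownian motion, at the Girsanov cost $(2\kappa)^{-1}\int|F(X_t)|^2dt$. We absorb most of $F$ into the Gaussian environment instead. Only the values of $F$ along the trajectory matter, so $F$ need not be divergence-free, provided that its restriction to the trajectory has a cheap divergence-free extension. We show that a region crossed $N$ times costs at most $N^p$ with $p<2$. The same cost controls the second moment of $N$, so the estimate closes.
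\item[(ii)] The upper bound uses the forward--backward martingale decomposition of Lyons and Zheng \cite{LZ}. The lower bound is a Cram\'er--Rao inequality. Deducing fluctuations from an exactly known response is a familiar idea; see, for example, \cite{BS,DS}. Our solution of the divergence equation by averaging over segments is modelled on Bogovski\u\i's \cite{Bo}.
\item[(iii)] We do not reach $d=3$. The obstacle is Proposition \ref{p:ext}. Heuristically, $N$ strands wound on a closed surface in $\R^3$ cost $N^{2+2\beta}$, and such surfaces would have to be excluded by a further probabilistic argument. We also do not prove that $\bar A_\kappa$ converges as $\kappa\to0$.
\end{itemize}
\end{remark}

\begin{example}
\begin{itemize}
\item[(1)] The von K\'arm\'an spectrum $\mathsf R(\xi)=|\xi|^2(1+|\xi|^2)^{-(d+2+2\beta)/2}\Pi(\xi)$ with $b^0=0$ satisfies Assumption \ref{a:rough}. The value $\beta=1/3$ gives Kolmogorov's $5/3$ law.
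\item[(2)] One may take for $b^0$ any smooth periodic divergence-free field of mean zero, uniformly shifted, and for $g$ an arbitrarily small multiple of the field in (1). Thus the orders $\kappa^{-1}$, $\kappa^{1/2}$ and $\kappa$ of shear and cellular flows all become order one under this perturbation.
\item[(3)] The spectrum $\mathsf R(\xi)=|\xi|^{-1}|\hat\eta(\xi)|^2\Pi(\xi)$ satisfies Assumption \ref{a:smooth}. Since $|\xi|^{-3}$ is locally integrable for $d\ge4$, this field has a smooth stationary Gaussian stream matrix. It therefore lies in the diffusive regime of \cite{Oe,FK,CWY}. Theorem \ref{t:smooth} applies uniformly to all small multiples of the non-local operators of \cite{CWY}, and to the ordinary differential equation $\dot X=b(X)$.
\end{itemize}
\end{example}

Section \ref{s:info} reduces both bounds to an estimate of one variational quantity. Section \ref{s:ext} is deterministic and constructs the divergence-free extension. The theorems are proved in Section \ref{s:proof}.

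\medskip
\noindent{\bf Notation.} $B(x,r)$ is an open ball, $a\vee a'=\max\{a,a'\}$, and $H^s$ is the $L^2$-Sobolev space on $\R^d$. A dyadic number is one of the form $2^{-j}$ with $j\ge0$. For a kernel $\eta$ we put $\eta_r=r^{-d}\eta(\cdot/r)$. The constants $c,C$ may change from line to line, and never depend on $\kappa$, $Z$ or the time.

\section{The information carried by a trajectory}\label{s:info}

In this section $\kappa>0$, and either Assumption \ref{a:rough} or Assumption \ref{a:smooth} holds.

\subsection{Preliminaries}
Write $g=g'+g''$, where $g'$ and $g''$ are independent copies of $g/\sqrt2$. Let $\HH$ be the Cameron--Martin space of $g''$. It consists of the continuous vector fields $h$ for which
\begin{equation}\label{e:CM}
\|h\|_\HH=\sup\Big\{\int\langle h,\phi\rangle\,dx:\ \phi\in C_c^\infty(\R^d;\R^d),\ \Var\int\langle g'',\phi\rangle\,dx\le1\Big\}
\end{equation}
is finite. This norm is translation invariant.

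A random $C^1$ vector field $F$ is called \emph{admissible} if $(F,b^0,g')$ is jointly stationary and independent of $(g'',W,Z)$, and $\|F\|_{C^1(B(0,1))}$ has moments of all orders. We include $F$ in the environment $\w=(F,b^0,g',g'')$, and denote the shifts of $\w$ by $\tau_x$.

If a local norm of a stationary field has moments of all orders, a union bound over unit cubes shows that its value at $x$ is at most $A(1+|x|)^{1/2}$, where $A$ has moments of all orders. Hence \eqref{e:sde} has a unique global solution (see \cite{Ve} for H\"older drifts), and
\begin{equation}\label{e:apriori}
\sup_{t\le T}|X_t|\le C\Big(1+A^2T^2+\sup_{t\le T}(|W_t|+|Z_t|)\Big).
\end{equation}
Since $\dv b=0$, Lebesgue measure is invariant for the process in each fixed environment, and the dual process has drift $-b$. With the stationarity of $\w$ this gives two standard facts; cf.\ \cite[Chapter 11]{KLO}.
\begin{itemize}
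\item[(S)] The law of $(\tau_{X_s}\w,\,X_{s+\cdot}-X_s,\,W_{s+\cdot}-W_s)$ does not depend on $s$. This remains true if a constant vector is added to $b$.
\item[(R)] If $Z=0$, then $(\tau_{X_T}\w,(X_{T-t}-X_T)_{t\le T})$ has the law of $(\w,(X_t)_{t\le T})$ with $b$ replaced by $-b$ in \eqref{e:sde}.
\end{itemize}

The quantity that replaces the Girsanov cost is
\begin{equation}\label{e:I}
\II_T(F)=\inf_{h\in\HH}\Big\{\|h\|_\HH^2+\frac1{2\kappa}\int_0^T|F(X_t)-h(X_t)|^2\,dt\Big\}.
\end{equation}
The infimum is taken separately for each trajectory, so $h$ may depend on the whole path. Clearly $\II_T(F)$ is non-decreasing in $T$.

\subsection{Two variance inequalities}
Let $\FF$ be the $\sigma$-field generated by $F,b^0,g',Z$ and $(X_t)_{t\le T}$. The next lemma identifies $\E\,\II_T(F)$ as the Fisher information in $\FF$ about a perturbation of the drift in the direction $F$.

\begin{lemma}\label{l:fisher}
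Let $F$ be admissible and $M=(2\kappa)^{-1/2}\int_0^T\langle F(X_t),dW_t\rangle$. Then
\[
\E\big[\E[M\mid\FF]^2\big]=\E\,\II_T(F).
\]
\end{lemma}

\begin{proof}
Expand $g''=\sum_n\zeta_nh_n$, where $(h_n)$ is an orthonormal basis of $\HH$ and the $\zeta_n$ are independent standard normal variables. Identify $\HH$ with $\ell^2$ through this basis. Define an $\FF$-measurable operator $\mathsf A\ge0$ on $\HH$ and an $\FF$-measurable vector $a\in\HH$ by
\[
\langle h,\mathsf Ah\rangle_\HH=\frac1{2\kappa}\int_0^T|h(X_t)|^2dt,\qquad
\langle a,h\rangle_\HH=\frac1{2\kappa}\int_0^T\langle F,h\rangle(X_t)\,dt .
\]
The operator $\mathsf A$ has finite trace, because $\sum_n|h_n(x)|^2=\E|g''(0)|^2$.

Take as reference measure the law under which $(X-Z)/\sqrt{2\kappa}$ is a Brownian motion independent of $(\w,Z)$. By Girsanov's theorem, $\Pp$ has the density
\[
\exp\Big(\frac1{2\kappa}\int_0^T\langle b(X_t),d(X-Z)_t\rangle-\frac1{4\kappa}\int_0^T|b(X_t)|^2dt\Big).
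\]
As a function of $\zeta$, this is an $\FF$-measurable multiple of $\exp(\sum_nm_n\zeta_n-\frac12\langle\zeta,\mathsf A\zeta\rangle)$, where $(m_n)\in\ell^2$ is $\FF$-measurable. So the conditional law of $\zeta$ given $\FF$ is Gaussian with covariance $(1+\mathsf A)^{-1}$. Now
\begin{equation}\label{e:M}
M=\frac1{2\kappa}\Big(\int_0^T\langle F(X_t),d(X-Z)_t\rangle-\int_0^T\langle F,b\rangle(X_t)\,dt\Big)
\end{equation}
is the sum of an $\FF$-measurable variable and $-\sum_na_n\zeta_n$. Therefore
\begin{align*}
\Var(M\mid\FF)=\langle a,(1+\mathsf A)^{-1}a\rangle_\HH
&=\sup_{h\in\HH}\big\{2\langle a,h\rangle_\HH-\|h\|^2_\HH-\langle h,\mathsf Ah\rangle_\HH\big\}\\
&=\frac1{2\kappa}\int_0^T|F(X_t)|^2dt-\II_T(F).
\end{align*}
The first term on the last line has expectation $\E M^2$, which is finite by (S). Taking expectations proves the lemma.
\end{proof}

\begin{proposition}\label{p:two}
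Let $T>0$.
\begin{itemize}
\item[(i)] For every unit vector $e$, regarded as a constant field,
$\E\langle X_T,e\rangle^2\cdot\E\,\II_T(e)\ge T^2$.
\item[(ii)] If $Z=0$, then for every admissible $F$,
\[
\E\Big(\int_0^T\dv F(X_t)\,dt\Big)^2\le4\,\E\,\II_T(F).
\]
\end{itemize}
\end{proposition}

\begin{proof}
(1) Take $F=e$, so that $M=\langle W_T,e\rangle/\sqrt{2\kappa}$. Girsanov's theorem and (S) for the drift $b+\e e$ give
\[
\E\Big[e^{\e M-\e^2T/(4\kappa)}\int_0^Tb(X_t)\,dt\Big]=T\,\E b(0)=0,\qquad \e\in\R .
\]
Differentiating at $\e=0$, we see that $M$ is orthogonal to $\int_0^Tb(X_t)dt$. It is also orthogonal to $Z_T$. Hence
\[
T=\E[\langle X_T,e\rangle M]=\E\big[\langle X_T,e\rangle\,\E[M\mid\FF]\big],
\]
and (i) follows from the Cauchy--Schwarz inequality and Lemma \ref{l:fisher}.

(2) Let $\hat X_t=X_{T-t}$, and let $\hat M$ be given by \eqref{e:M} with $(\hat X,-b)$ in place of $(X,b)$. The drift terms cancel in $M+\hat M$. The Riemann sums of the two It\^o integrals add up to
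\[
-\sum_i\langle F(X_{t_{i+1}})-F(X_{t_i}),X_{t_{i+1}}-X_{t_i}\rangle,
\]
which tends in probability to $-2\kappa\int_0^T\dv F(X_t)dt$. Thus
\begin{equation}\label{e:LZ}
\int_0^T\dv F(X_t)\,dt=-M-\hat M .
\end{equation}
The left side is $\FF$-measurable, so it also equals $-\E[M\mid\FF]-\E[\hat M\mid\FF]$. The map in (R) changes neither $\FF$ nor $\II_T(F)$. By Lemma \ref{l:fisher} for the drifts $b$ and $-b$, both conditional expectations have second moment $\E\,\II_T(F)$. This proves (ii).
\end{proof}

\section{Divergence-free extension from a family of arcs}\label{s:ext}

Let $\beta\in(0,1/2)$, and put
\[
s_0=\frac d2+\beta,\qquad p=1+\frac{1+2\beta}{d-2}\in(1,2).
\]
Since $d\ge4$, we have, for $0<\alpha<\beta$,
\begin{align*}
(2+\beta)(d-2)-(1+2\beta)(d-1-\beta)&=(1-\beta)(d-3-2\beta)>0,\\
2(d-2)-(1+\alpha)(d-1-\alpha)&=(1-\alpha)(d-3-\alpha)>0 .
\end{align*}
We can therefore fix $\alpha\in(0,\beta)$ close to $\beta$, and then $\sigma$ and $\mu$, so that
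\begin{equation}\label{e:par}
p-1<\sigma<\min\Big\{\frac2{d-2},\frac{2+\alpha}{d-1-\alpha}\Big\},\qquad
1+\alpha<\mu<\min\Big\{1+2\beta,\frac{2(d-2)}{d-1-\alpha}\Big\}.
\end{equation}
The constants in this section depend only on $d$ and these exponents.

Let $v:\R^d\to\R^d$ satisfy $|v(x)|\le1$ and $|v(x)-v(y)|\le|x-y|^\alpha$, and let $r_*\in(0,1]$. An \emph{arc} is a continuous map $\gamma$ from a compact interval of length at most $1$ into $\R^d$ such that, for all $s,t$,
\begin{equation}\label{e:arc}
\Big|\gamma(t)-\gamma(s)-\int_s^tv(\gamma(u))\,du\Big|\le r_*\vee|t-s|^{1/(1-\alpha)} .
\end{equation}
Let $S$ be the union of the ranges of $N\ge1$ arcs. For $r\in[r_*,1]$, let $S_r$ be a maximal $r$-separated subset of $S$.

\subsection{Covering estimates}
Put $\Lambda(x)=|v(x)|^{1/\alpha}\le1$. Near $x$, arcs are almost straight on scales below $\Lambda(x)$. They can coil tightly only where they are slow.

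\begin{lemma}\label{l:count}
Let $r\in[r_*,1]$, $\lambda\ge r$, $\ell\ge r$ and $x\in\R^d$. Then
\begin{align}
\#\{y\in S_r:\Lambda(y)\le\lambda\}&\le CN\lambda^\alpha/r,\label{e:count1}\\
\#\big(S_r\cap B(x,\ell)\big)&\le CN(\ell/r)\,(\ell\vee\Lambda(x))^{\alpha-1}.\label{e:count2}
\end{align}
In particular, $\#S_r\le CN/r$.
\end{lemma}

\begin{proof}
(1) We first show that every arc satisfies
\begin{equation}\label{e:disp}
\Lambda(\gamma(s))\le\lambda,\quad |t-s|\le r\lambda^{-\alpha}\quad\Longrightarrow\quad|\gamma(t)-\gamma(s)|\le4r .
\end{equation}
Let $D$ be the maximum of $|\gamma(t)-\gamma(s)|$ over these $t$. As $r\lambda^{-\alpha}\le r^{1-\alpha}$, the right side of \eqref{e:arc} is at most $r$. So $D\le r+r\lambda^{-\alpha}(\lambda^\alpha+D^\alpha)$, which gives $D/r\le2+(D/r)^\alpha$. Since $\alpha<1/2$, this forces $D\le4r$.

By \eqref{e:disp}, during a time interval of length $r\lambda^{-\alpha}$ an arc visits at most $C$ points $y\in S_r$ with $\Lambda(y)\le\lambda$. This proves \eqref{e:count1}.

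(2) Write $\Lambda=\Lambda(x)$, and define $\lambda$ and $\delta$ by $\lambda^\alpha=2(\ell\vee\Lambda)^\alpha$ and $(9\delta)^\alpha=1/4$. All $y\in B(x,\ell)$ have $\Lambda(y)\le\lambda$. If $\ell\ge\delta\Lambda$, then \eqref{e:count2} follows from \eqref{e:count1}.

Let $\ell<\delta\Lambda$. Cut the time interval of each arc into at most $C\Lambda^{\alpha-1}$ windows of length at most $\delta\Lambda^{1-\alpha}=2\delta\Lambda\lambda^{-\alpha}$. Consider a window in which the arc visits $B(x,\ell)$. By \eqref{e:disp} with $2\delta\Lambda$ in place of $r$, the arc stays in $B(x,9\delta\Lambda)$ during this window, and there $|v-v(x)|\le\Lambda^\alpha/4$. For $s,t$ in the window, the right side of \eqref{e:arc} is at most $\ell+\Lambda^\alpha|t-s|/4$. Hence
\[
|\gamma(t)-\gamma(s)|\ge\tfrac12\Lambda^\alpha|t-s|-\ell .
\]
All visits to $B(x,\ell)$ in the window thus occur in an interval of length $6\ell\Lambda^{-\alpha}=12\ell\lambda^{-\alpha}$. By step (1), they account for at most $C\ell/r$ points of $S_r$. Summing over windows and arcs gives \eqref{e:count2}.
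\end{proof}

\subsection{Construction of the extension}

\begin{proposition}\label{p:ext}
Let $F\in C^1_c(B(0,1);\R^d)$ with $\|F\|_{C^1}\le1$. There is a divergence-free $h\in C_c^\infty(B(0,2);\R^d)$ such that
\begin{equation}\label{e:ext}
\|h\|_{H^{s_0}}^2\le CN^p,\qquad \sup_S|F-h|^2\le CN^{p-1}r_*^{\mu}.
\end{equation}
\end{proposition}

\begin{proof}
We first remove the divergence of $F$ by a flow along segments that avoid $S$ where possible. We then smooth the result, more strongly at greater distance from $S$. Write $B=B(0,1)$ and $\e_r=Nr^{d-2}$.

(1) \emph{Visibility.} For dyadic $r\ge r_*$, say that $y$ \emph{sees $z$ at scale $r$} if the segment from $y$ to $z$ stays at distance more than $6r$ from $S$. Let $G_r$ be the set of $y\in B$ that see, at scale $r$, a subset of $B$ of measure at least $\frac34|B|$. These sets grow as $r$ decreases.

A blocked segment meets the closed ball of radius $7r$ about some $x'\in S_r$. For given $y\in B$ and $x'$, this happens for a set of $z\in B$ of measure at most $C(r/|y-x'|)^{d-1}$. Therefore
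\begin{equation}\label{e:vis}
\I_{B\setminus G_r}(y)\le Cr^{d-1}\sum_{x'\in S_r}|y-x'|^{1-d}.
\end{equation}
Integrating and using Lemma \ref{l:count}, we find $C_1\ge1$ with $|B\setminus G_r|\le\frac12C_1\e_r|B|$. Let $r_0$ be the largest dyadic number with $C_1\e_{r_0}\le1$. Then $c\le\e_{r_0}\le1$. By \eqref{e:par} we have $\mu/(d-2)\le p-1$, and so
\begin{equation}\label{e:eps}
\e_{r_*}^{\mu/(d-2)}\le N^{p-1}r_*^\mu .
\end{equation}
If $r_*>r_0$, this shows that $h=0$ satisfies \eqref{e:ext}. Assume from now on that $r_*\le r_0$, so that $|G_{r_0}|\ge|B|/2$. Let $r_1\le r_0$ be the smallest dyadic number with $r_1\ge r_*$.

(2) \emph{Removing the divergence.} For $y\in B$, let $r(y)$ be the largest dyadic $r\in[r_1,r_0]$ with $y\in G_r$. If there is none, put $r(y)=0$, and agree that every point is seen at scale $0$. For $y\in B$ and $y'\in G_{r_0}$, let $V(y,y')$ be the set of $z\in B$ seen by $y$ at scale $r(y)$ and by $y'$ at scale $r_0$. Its measure is at least $|B|/2$.

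Let $[y,z]$ denote the vector measure given by the unit tangent times arc length on the segment from $y$ to $z$. Its divergence is $\delta_y-\delta_z$. Define
\[
w=\int_B\frac{\dv F(y)}{|G_{r_0}|}\int_{G_{r_0}}\frac1{|V(y,y')|}\int_{V(y,y')}\big([y,z]+[z,y']\big)\,dz\,dy'\,dy .
\]
As $\int\dv F=0$, we have $\dv w=\dv F$. In polar coordinates about $y$, one sees that the positive measure $\int_B|[y,z]|\,dz$ has a density at most $C|\cdot-y|^{1-d}$. So $w$ is a function with $|w|\le C$, supported in $\bar B$.

Let $r\in[r_1,r_0]$ be dyadic and $x\in S$. The segments $[z,y']$ above do not meet $B(x,6r)$. Neither do the segments $[y,z]$ with $y\in G_r$, since then $r(y)\ge r$. Hence, for a.e.\ $u\in B(x,6r)$ and every $\ell\ge r$, \eqref{e:vis} gives
\begin{align*}
|w(u)|&\le C\int_{B\setminus G_r}|u-y|^{1-d}dy\\
&\le C\ell+Cr^{d-1}\sum_{x'\in S_r}\int_{\{|y-u|\ge\ell\}}|u-y|^{1-d}|y-x'|^{1-d}dy\\
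&\le C\ell+Cr^{d-1}\sum_{x'\in S_r}(\ell+|x-x'|)^{2-d}\\
&\le C\ell+C\e_r\,\ell^{3-d}(\ell\vee\Lambda(x))^{\alpha-1}.
\end{align*}
In the last step we applied \eqref{e:count2} to the balls $B(x,2^j\ell)$, $j\ge0$. Choose $\ell=\ell_r(x)$ as the solution of
\[
\ell^{d-2}(\ell\vee\Lambda(x))^{1-\alpha}=\e_r .
\]
Since $r^{d-2}\le\e_r\le1$ and $\Lambda(x)\le1$, we have
\begin{equation}\label{e:ell}
r\le\ell_r(x)\le\lambda_r:=\e_r^{1/(d-1-\alpha)} .
\end{equation}
With this choice, $|w|\le C\ell_r(x)$ a.e.\ on $B(x,6r)$.

(3) \emph{Oscillation near $S$.} The field $h^0=F-w$ is bounded, divergence-free and supported in $\bar B$. For $x\in S$ put
\[
a_r(x)=\operatorname*{ess\,sup}_{B(x,6r)}|h^0-F(x)| .
\]
We always have $a_r(x)\le C$. By step (2), $a_r(x)\le C\ell_r(x)$ for dyadic $r\in[r_1,r_0]$.

For such $r$, sort the points of $S_r$ into the class $\{\Lambda\le\lambda_r\}$ and the classes $\{\lambda/2<\Lambda\le\lambda\}$, where $\lambda=2^j\lambda_r\le2$ and $j\ge1$. On the class with upper endpoint $\lambda$ we have $\ell_r\le C(\e_r\lambda^{\alpha-1})^{1/(d-2)}$. By \eqref{e:count1}, this class contributes at most
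\[
C(N/r)\,\lambda^\alpha(\e_r\lambda^{\alpha-1})^{2/(d-2)}
\]
to $\sum_{x\in S_r}a_r(x)^2$. This is a power of $\lambda$, so it is largest at $\lambda=\lambda_r$ or at $\lambda=2$. Its values there are constant multiples of $(N/r)\e_r^{(2+\alpha)/(d-1-\alpha)}$ and $(N/r)\e_r^{2/(d-2)}$. There are at most $C(1+\log(1/\e_r))$ classes, so by \eqref{e:par} the sum is at most $C(N/r)\e_r^\sigma$.

For $r>r_0$ the sum is at most $CN/r$, and $\e_r\ge c$. Since $Nr^{-1-2\beta}=N^p\e_r^{1-p}$, we conclude that for all dyadic $r\ge r_1$,
\begin{equation}\label{e:osc}
r^{-2\beta}\sum_{x\in S_r}a_r(x)^2\le CN^p\min\big\{\e_r^{\sigma-(p-1)},\e_r^{-(p-1)}\big\}.
\end{equation}

(4) \emph{Smoothing.} Let $\eta\in C_c^\infty(B)$ be an even probability density, and set $\Theta(x)=\int_1^2(x/s)\eta_s(x)\,ds$. Then $\Theta\in C_c^\infty(B(0,2);\R^d)$, $\int\Theta=0$ and $\dv(r\Theta_r)=\eta_r-\eta_{2r}$. Define antisymmetric matrix fields by
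\[
K^r_{ij}=r\big((\Theta_r)_j*h^0_i-(\Theta_r)_i*h^0_j\big).
\]
Because $\dv h^0=0$, we have $\dv K^r=(\eta_r-\eta_{2r})*h^0$. The cutoff $\chi^r=\eta_r*\I_{\{\dist(\cdot,S)\le2r\}}$ equals $1$ near $S$, and is supported in $\bigcup_{x\in S_r}B(x,4r)$. Put
\[
h=\eta*h^0+\sum_{r\text{ dyadic},\ r_1\le r\le1/2}\dv(\chi^rK^r).
\]
This field is smooth, divergence-free and supported in $B(0,2)$. On $S$ the sum telescopes, and $h=\eta_{r_1}*h^0$. By \eqref{e:ell} and \eqref{e:par},
\[
\sup_S|F-h|^2\le\sup_Sa_{r_1}^2\le C\e_{r_1}^{2/(d-1-\alpha)}\le C\e_{r_1}^{\mu/(d-2)} .
\]
Together with $r_1\le2r_*$ and \eqref{e:eps}, this is the second bound in \eqref{e:ext}.

Since $\int\Theta=0$, we may subtract the constant $F(x)$ from $h^0$ in the definition of $K^r$. It follows that $|\nabla^n\dv(\chi^rK^r)|\le C_nr^{-n}a_r(x)$ on $B(x,4r)$ for $x\in S_r$ and $n\ge0$. Interpolation between $L^2$ and $H^d$ gives
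\[
\|\dv(\chi^rK^r)\|^2_{H^{s_0}}\le Cr^{d-2s_0}\sum_{x\in S_r}a_r(x)^2 .
\]
Here $d-2s_0=-2\beta$. The numbers $\e_r$ form a geometric sequence, so the square roots of the bounds \eqref{e:osc} have sum at most $CN^{p/2}$. As $\|\eta*h^0\|_{H^{s_0}}\le C$, the first bound in \eqref{e:ext} follows.
\end{proof}

\section{Proofs of Theorems \ref{t:main} and \ref{t:smooth}}\label{s:proof}

We first bound the information by the time that the trajectory spends near itself,
\[
\JJ_T=\int_0^T\!\!\int_0^T\I_{\{|X_t-X_s|\le8\}}\,ds\,dt .
\]

\begin{lemma}\label{l:IJ}
Suppose that Assumption \ref{a:rough} holds and $Z=0$. For every admissible $F$ there is $C_F<\infty$ such that, for all $\kappa\in(0,1]$ and all integers $T\ge1$,
\[
\E\,\II_T(F)\le C_F\,(\E\JJ_T)^{p-1}\,T^{2-p}.
\]
\end{lemma}

\begin{proof}
(1) \emph{Cutting the trajectory into arcs.} Put $r_*=\kappa^{1/\mu}$ and $\vartheta=(1-\mu/2)/(1-\alpha)$. By \eqref{e:par}, $0<\vartheta<1/2$. Fix $\varphi\in C_c^\infty(B(0,5))$ equal to $1$ on $B(0,4)$, and $C_2\ge1$ such that $\|\varphi u\|_{C^\alpha(\R^d)}\le C_2\|u\|_{C^\alpha(B(0,5))}$ for all $u$. For $n\ge0$, let $Y_n$ be the smallest integer such that, for $s,t\in[n,n+1]$,
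\begin{gather*}
Y_n\ge C_2\big(1+\|b\|_{C^\alpha(B(X_t,7))}+\|F\|_{C^1(B(X_t,7))}\big),\\
\sqrt2\,|W_t-W_s|\le|t-s|^\vartheta\quad\text{whenever }|t-s|\le1/Y_n .
\end{gather*}
By (S), the $Y_n$ have the same law. Their moments of every order are bounded uniformly in $\kappa$. This follows from \eqref{e:apriori}, the growth bound preceding it, and the moments of a H\"older norm of $W$ with exponent in $(\vartheta,1/2)$.

For $n<T$, cut $[n,n+1]$ into $Y_n$ equal closed intervals, called pieces. For each piece $J$, the set $X(J)$ has diameter at most $2$. For $z$ in the lattice $d^{-1/2}\mathbb Z^d$, let $\mathcal A_z$ be the family of pieces $J$ for which $X(J)$ meets $B(z,2)$. Put
\[
N_z=\#\mathcal A_z,\qquad \Xi_z=C_2\big(1+\|b\|_{C^\alpha(B(z,5))}\big),\qquad A_z=\|F\|_{C^1(B(z,1))}.
\]
If $J\in\mathcal A_z$, then $X(J)\subset B(z,4)$ and $\Xi_z\vee A_z\le|J|^{-1}$.

The path $u\mapsto X_{u/\Xi_z}$, $u\in\Xi_zJ$, is then an arc for the field $v=\varphi(\cdot-z)\,b/\Xi_z$. Indeed, its time interval has length at most $1$, and the left side of \eqref{e:arc} is at most
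\[
\sqrt\kappa\,|t-s|^\vartheta=r_*^{\mu/2}\big(|t-s|^{1/(1-\alpha)}\big)^{1-\mu/2}\le r_*\vee|t-s|^{1/(1-\alpha)} .
\]

(2) \emph{A competitor in \eqref{e:I}.} Use a smooth periodic partition of unity to write $F=\sum_zF_z$, with $F_z$ supported in $B(z,1)$ and $\|F_z\|_{C^1}\le CA_z$. If $N_z=0$, put $h_z=0$. Otherwise Proposition \ref{p:ext} gives a divergence-free $h_z\in C_c^\infty(B(z,2);\R^d)$ such that, for $t\le T$,
\[
\|h_z\|_{H^{s_0}}^2\le CA_z^2N_z^p,\qquad
|F_z-h_z|^2(X_t)\le C\kappa A_z^2N_z^{p-1}\I_{B(z,2)}(X_t).
\]
Let $h=\sum_zh_z$, which is a finite sum. The supports have bounded overlap, so $\|h\|_{H^{s_0}}^2\le C\sum_z\|h_z\|_{H^{s_0}}^2$.

Each $h_z$ has integral zero, being divergence-free and compactly supported. The Poincar\'e inequality on the balls $B(z,2)$ therefore gives
\[
\Big|\int\langle h,\phi\rangle\,dx\Big|\le C\Big(\sum_z\|h_z\|_{L^2}^2\Big)^{1/2}\|\nabla\phi\|_{L^2},
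\]
that is, $\int|\xi|^{-2}|\hat h|^2d\xi\le C\sum_z\|h_z\|_{L^2}^2$. Since $\Pi\hat h=\hat h$, formula \eqref{e:CM} and Assumption \ref{a:rough}(i) yield
\[
\|h\|_\HH^2\le C\int|\xi|^{-2}(1+|\xi|)^{d+2+2\beta}|\hat h(\xi)|^2d\xi\le C\sum_zA_z^2N_z^p .
\]
The time spent in $B(z,2)$ is at most $N_z$, so the second term in \eqref{e:I} has the same bound. Consequently,
\begin{equation}\label{e:Ibound}
\II_T(F)\le C\sum_zA_z^2N_z^p\le C\sum_z\Big(\sum_{J\in\mathcal A_z}|J|^{-2}\Big)^p .
\end{equation}

(3) \emph{Averaging.} Let $q=(4p-2)/(2-p)$. H\"older's inequality with weights $2(p-1)/p$ and $(2-p)/p$ gives
\[
\Big(\sum_{J\in\mathcal A_z}|J|^{-2}\Big)^p\le\Big(\sum_{J\in\mathcal A_z}|J|\Big)^{2(p-1)}\Big(\sum_{J\in\mathcal A_z}|J|^{-q}\Big)^{2-p}.
\]
The sum $\sum_{J\in\mathcal A_z}|J|$ is at most the time spent in $B(z,4)$, and the squares of these times add up to at most $C\JJ_T$. Each piece belongs to at most $C$ of the families $\mathcal A_z$. Applying H\"older's inequality to the sum over $z$ and the expectation in \eqref{e:Ibound}, we obtain
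\[
\E\,\II_T(F)\le C(\E\JJ_T)^{p-1}\Big(\sum_{n<T}\E Y_n^{q+1}\Big)^{2-p}\le C_F(\E\JJ_T)^{p-1}T^{2-p}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:main}]
(1) Choose an even, non-negative $\chi\in C_c^\infty(\R^d)$ with $\chi*\chi\ge1$ on the closed ball of radius $8$. Let $\mathcal W$ be a white noise on $\R^d$, independent of everything else, and put $F^*=(\nabla\Delta^{-1}\chi)*\mathcal W$. The kernel $\nabla\Delta^{-1}\chi$ and all its derivatives are square integrable, because $d\ge3$. So $F^*$ is a smooth stationary Gaussian field, and it is admissible.

Its divergence has covariance $\chi*\chi$ and is independent of $X$. By Proposition \ref{p:two}(ii) and Lemma \ref{l:IJ}, for integers $T\ge1$,
\[
\E\JJ_T\le\E\Big(\int_0^T\dv F^*(X_t)\,dt\Big)^2\le C(\E\JJ_T)^{p-1}T^{2-p}.
\]
Since $\E\JJ_T\le T^2$ is finite and $p<2$, it follows that
\begin{equation}\label{e:J}
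\E\JJ_T\le CT .
\end{equation}
By (S), $\E\JJ_T=2\int_0^T(T-s)\Pp(|X_s|\le8)\,ds$. Dividing by $T$ and letting $T\to\infty$ proves the second assertion in \eqref{e:main}. Moreover, \eqref{e:J}, Lemma \ref{l:IJ} and monotonicity in time show that every admissible $F$ satisfies
\begin{equation}\label{e:Ilin}
\E\,\II_t(F)\le C_F\,t,\qquad t\ge1,\quad 0<\kappa\le1 .
\end{equation}

(2) The lower bound in \eqref{e:main} follows from Proposition \ref{p:two}(i) and \eqref{e:Ilin} with $F=e$.

For the upper bound, put $k'_{ij}=\Delta^{-1}(\partial_jg_i'-\partial_ig_j')$. By Assumption \ref{a:rough}(ii), this is a stationary Gaussian field with $\dv k'=g'$ and $\E|\nabla k'(x)-\nabla k'(0)|^2\le C|x|^{2\beta}$. Its local $C^1$ norms thus have moments of all orders. The fields $F^0=(k^0)^{\sf T}e$ and $F'=(k')^{\sf T}e$ are admissible, and their divergences are $\langle b^0,e\rangle$ and $\langle g',e\rangle$. By Proposition \ref{p:two}(ii) and \eqref{e:Ilin},
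\[
\E\Big(\int_0^t\langle b^0(X_s),e\rangle ds\Big)^2+\E\Big(\int_0^t\langle g'(X_s),e\rangle ds\Big)^2\le Ct .
\]
The same bound holds for $g''$, since $g'$ and $g''$ play symmetric roles in \eqref{e:sde}. Adding the Brownian term, we get $\E\langle X_t,e\rangle^2\le Ct$.

(3) Fix $\kappa$. Identity \eqref{e:LZ} for the fields of step (2), the Burkholder--Davis--Gundy inequality and (S) show that $\sup_{t\ge1}t^{-2}\E|X_t|^4<\infty$. Hence the second moments of $t^{-1/2}X_t$ converge along every sequence along which its law converges. The bounds on $\bar A_\kappa$ now follow from \eqref{e:main}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:smooth}]
(1) Let first $\kappa>0$ and $T\ge1$, and put $U=\sqrt{2\kappa}\,W+Z$. Cut $[0,T]$ when $\int_0^t|b(X_s)|ds$ first reaches each integer, and also at the times
\[
\sigma_0=0,\qquad \sigma_{j+1}=\inf\{t>\sigma_j:|U_t-U_{\sigma_j}|\ge1\}.
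\]
The increments $\sigma_{j+1}-\sigma_j$ are independent and identically distributed, and Doob's inequality gives $\Pp(\sigma_1\le s)\le(2d+1)s$. Together with (S), this shows that the number $\mathsf N$ of cutting times has mean at most $CT$.

Let $S$ be the union of the closed balls of radius $4$ about the positions of $X$ at the cutting times. Then $S$ contains the unit neighbourhood of $X([0,T])$. For a unit vector $\theta$, the projection $S^\theta$ of $S$ onto $\theta^\perp$ has $(d-1)$-dimensional measure at most $C\mathsf N$.

(2) Let $d\theta$ be the uniform probability measure on the unit sphere, and define
\[
h^0(x)=d\int\langle\theta,e\rangle\,\theta\,\I_{\{(x+\R\theta)\cap S\ne\emptyset\}}\,d\theta,\qquad h=\eta*h^0 .
\]
Then $h^0=e$ on $S$, so $h=e$ on $X([0,T])$.

Let $\phi\in C_c^\infty(\R^d;\R^d)$, and for $y\in\theta^\perp$ put $\Phi_\theta(y)=\int_\R\langle\theta,(\eta*\phi)(y+s\theta)\rangle ds$. The Fourier transform of $\Phi_\theta$ is the restriction of $\hat\eta\,\langle\theta,\hat\phi\rangle$ to $\theta^\perp$. By Plancherel's theorem, rotation invariance and Assumption \ref{a:smooth},
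\[
\int\|\Phi_\theta\|_{L^2(\theta^\perp)}^2d\theta=c_d\int_{\R^d}|\xi|^{-1}|\hat\eta(\xi)|^2\,|\Pi(\xi)\hat\phi(\xi)|^2d\xi\le C\Var\int\langle g'',\phi\rangle\,dx .
\]
On the other hand, the Cauchy--Schwarz inequality gives
\[
\Big|\int\langle h,\phi\rangle\,dx\Big|=d\,\Big|\int\langle\theta,e\rangle\int_{S^\theta}\Phi_\theta(y)\,dy\,d\theta\Big|
\le C\mathsf N^{1/2}\Big(\int\|\Phi_\theta\|_{L^2(\theta^\perp)}^2d\theta\Big)^{1/2}.
\]
By \eqref{e:CM}, $\II_T(e)\le\|h\|_\HH^2\le C\mathsf N$. Proposition \ref{p:two}(i) now yields $\E\langle X_T,e\rangle^2\ge cT$, with $c$ independent of $\kappa$ and $Z$.

(3) Since $b$ is locally Lipschitz, the solution of \eqref{e:sde} converges almost surely, as $\kappa\to0$, to the solution with $\kappa=0$. The right side of \eqref{e:apriori} is square integrable and does not depend on $\kappa$. By dominated convergence, the bound also holds for $\kappa=0$.
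\end{proof}

\end{document}
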